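\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cat}{\textsc{CAT}}
\newcommand{\ph}{\varphi}
\newcommand{\size}[1]{\lvert #1\rvert}

\begin{document}

\title{Simplices, cubes and biautomaticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Groups acting geometrically on systolic complexes or on $\cat(0)$
  cube complexes are biautomatic, and Levitt and McCammond conjectured
  that this remains true for $\cat(0)$ complexes in which triangles
  and squares are mixed.  We prove one theorem containing all three
  statements.  It applies to complexes built from simplices and cubes
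  of arbitrary dimensions whose vertex links are flag and have no
  induced cycle with at least four edges and length less than $2\pi$.
  The normal forms are canonical geodesics for the metric in which a
  diagonal of a $k$-cube has length $k+1$.  Their fellow traveling
  constant depends only on the dimension of the cubes.
\end{abstract}
\maketitle

\section{Introduction}

Nonpositive curvature can be checked locally in a piecewise Euclidean
complex, but it does not by itself provide good normal forms for the
fundamental group.  Indeed, Leary and Minasyan have found $\cat(0)$
groups that are not biautomatic \cite{LeMi}.  The positive results
start with the theorems of Gersten and Short on triangle complexes and
on square complexes \cite{GeSh}, each of which now has a version in
every dimension \cite{NiRe,JaSw,Sw}.

\begin{thm}[Niblo--Reeves, Januszkiewicz--\'Swi\c{a}tkowski]\label{thm:pure}
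  A group acting geometrically on a $\cat(0)$ cube complex or on a
  systolic complex is biautomatic.
\end{thm}

Levitt and McCammond proposed to unify these two theories, beginning
in dimension two \cite[Conjecture~1.2]{LeMc}.

\begin{conj}[Levitt--McCammond]\label{conj:lm}
  If $K$ is a compact nonpositively curved complex made of unit
  squares and unit equilateral triangles, then $\pi_1(K)$ is
  biautomatic.
\end{conj}

They constructed canonical geodesics in the $1$-skeleton of the
universal cover and proved that these fellow travel in each periodic
flat, with a constant depending on the flat.  Kandybo later gave
compact examples in which these geodesics do not fellow travel
\cite{Ka}.  Oyakawa has recently proved the analogous statement for
triangles and pentagons, and records Conjecture~\ref{conj:lm} as open
\cite{Oy}.  The bucolic complexes of \cite{BCCGO} do generalize both
systolic and $\cat(0)$ cube complexes.  In a bucolic complex, however,
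a triangle and a square with a common edge lie in a prism, so the
mixed complexes of the conjecture are excluded.

We prove the conjecture together with its extension to simplices and
cubes of all dimensions.  A complex built from unit regular simplices
and unit cubes satisfies the \emph{link condition} if each vertex link
is a flag complex in which every cycle with at least four edges and
length less than $2\pi$ has a diagonal.  For cube complexes this is
Gromov's condition, for simplicial complexes it is local
$6$-largeness, and for triangle-square complexes it is nonpositive
curvature.  All actions below are by cellular isometries.

\begin{thm}[Main theorem]\label{thm:main}
  Let $X$ be a simply connected simplex-cube complex satisfying the
  link condition.  Then $X$ is contractible, and every group acting
  geometrically on $X$ is biautomatic.
\end{thm}

\begin{cor}\label{cor:main}
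  A compact nonpositively curved complex built from unit equilateral
  triangles, unit regular tetrahedra and unit cubes of any dimensions
  has a biautomatic fundamental group.  In particular,
  Conjecture~\ref{conj:lm} is true.
\end{cor}

The main new ingredient is a change of metric: an edge is given length
$2$, and a diagonal of a $k$-cube is given length $k+1$.  In this
metric there is always a largest first move towards a given vertex.
Repeating that move produces paths that specialize to the normal cube
paths of \cite{NiRe} and the directed geodesics of \cite{JaSw}.  They
fellow travel with constant $65(d+1)$, where $d\geq 2$ bounds the
dimension of the cubes (Theorem~\ref{thm:ft}).  Thus a single constant
serves for all $\cat(0)$ triangle-square complexes, which no choice of
$1$-skeleton geodesics can achieve (Remark~\ref{rem:weights}).

Sections~\ref{sec:npc} and~\ref{sec:biaut} fix terminology.
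Section~\ref{sec:gradients} describes how a distance function ought to
look near one vertex, and Section~\ref{sec:dev} proves that it does.
The canonical paths are defined in Section~\ref{sec:normal} and shown
to fellow travel in Section~\ref{sec:ft}.  Section~\ref{sec:final}
proves regularity and discusses what is left open.

\section{Nonpositive curvature}\label{sec:npc}

We refer to \cite{BrHa} for piecewise Euclidean complexes and their
links.

\begin{defn}[Simplex-cube complexes]
  A \emph{simplex-cube complex} is a connected finite-dimensional
  piecewise Euclidean complex in which every cell is a regular simplex
  or a cube with unit edges.  The vertices of the link of a vertex $v$
  are the oriented edges leaving $v$, which we call \emph{directions}
  at $v$.  An edge of the link is \emph{short} if it is the corner of
  a triangle and \emph{long} if it is the corner of a square.  We
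  write $a\sim b$ and $a\perp b$ in these two cases, and in either
  case the directions $a$ and $b$ are \emph{adjacent}.  Short edges
  have \emph{weight} $2$ and long edges have weight $3$, so that
  weight $12$ corresponds to length $2\pi$.  A set of edges is
  \emph{pure} if they are all short or all long, and \emph{mixed}
  otherwise.  Every simplex of a link is pure.
\end{defn}

Cycles in links are always embedded, and a \emph{diagonal} of a cycle
is an edge joining two of its nonconsecutive vertices.  We use the
link condition through flagness and the following lemma.

\begin{lem}[Light cycles]\label{lem:cycles}
  Under the link condition, every cycle of weight less than $12$ in a
  link is pure.  If such a cycle has at least four edges, then they
  are short and it has a short diagonal.
\end{lem}

\begin{proof}
  A $3$-cycle spans a simplex.  A diagonal cuts a $4$-cycle into two
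  pure $3$-cycles with a common edge, and the edges cannot all be
  long.  A $5$-cycle of weight less than $12$ has at most one long
  edge, so a diagonal cuts it into a $3$-cycle and a $4$-cycle of
  weight less than $12$.  Both are pure and they share an edge.
\end{proof}

\begin{prop}[Metric curvature]\label{prop:metric}
  A locally finite nonpositively curved simplex-cube complex whose
  simplices have dimension at most $3$ satisfies the link condition.
\end{prop}

\begin{proof}
  A vertex link $L$ is a compact $\cat(1)$ complex.  It is simplicial
  by the uniqueness of geodesics of length less than $\pi$, and its
  homotopically nontrivial loops have length at least $2\pi$.  Its
  short simplices and its long simplices form subcomplexes $L_s$ and
  $L_l$ that share only vertices.  Hence every mixed cycle is
  homotopically nontrivial, and $L_s$ and $L_l$ are locally convex and
  therefore $\cat(1)$.  By Gromov's criterion $L_l$ is flag.

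  The complex $L_s$ has dimension at most $2$.  Its vertex links have
  girth at least $6$, since five dihedral angles of a regular
  tetrahedron sum to less than $2\pi$, and its homotopically
  nontrivial edge loops have at least six edges.  By
  \cite[Corollary~1.5]{JaSw} these properties make $L_s$ $6$-large,
  that is, flag with a diagonal in every $4$-cycle and $5$-cycle.  The
  link condition follows.
\end{proof}

From now on $X$ is a simply connected simplex-cube complex satisfying
the link condition.

\begin{defn}[Steps]
  If $a$ is a direction at $v$, then $va$ is its endpoint and $\bar a$
  is the reverse direction at $va$.  A \emph{step} at $v$ is a
  nonempty set $A$ of directions with $a\perp b$ for all distinct
  $a,b\in A$.  It spans a cube.  We write $vA$ for the opposite corner
  and $\bar A$ for the step from $vA$ back to $v$.  The notation
  $c\perp A$ means that $c\perp a$ for all $a\in A$.

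  When $a\perp b$ at $v$, we also write $b$ for the parallel direction
  at $va$.  This identifies the directions $\perp a$ at $v$ with the
  directions $\perp\bar a$ at $va$.  When $a\sim b$, we write $b-a$
  for the third side of the triangle, directed from $va$ to $vb$.
  This identifies the directions $\sim a$ at $v$ with the directions
  $\sim\bar a$ at $va$.  By flagness both identifications preserve
  adjacency.
\end{defn}

\begin{defn}[The step graph]
  The \emph{step graph} $\Gamma$ is obtained from the vertex set of
  $X$ by joining $v$ to $vA$ by an arc of $\size A+1$ unit edges, one
  arc for each pair $\{A,\bar A\}$.  Its metric is denoted $D$.  The
  word vertex continues to mean a vertex of $X$.
\end{defn}

\section{Biautomaticity}\label{sec:biaut}

The general theory is in \cite{ECHLPT}.  Since our groups may have
torsion, we work with paths in a graph as in \cite{Sw}.  Paths have
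unit speed and stay at their endpoint once they reach it.  Two paths
$\alpha$ and $\beta$ \emph{$k$-fellow travel} if $\alpha(t)$ is within
$k$ of $\beta(t)$ for all $t\geq0$.

\begin{defn}[Regular path systems]
  Let $G$ act on a graph $\Gamma$.  An \emph{automaton over
    $(G,\Gamma)$} is a directed graph with a $G$-action, invariant
  sets of start and accept states, and an equivariant map to $\Gamma$
  that sends edges to edges and is finite-to-one on states.  It
  \emph{accepts} the images of the directed paths from start states to
  accept states.  A set of paths is \emph{regular} if it is the set
  accepted by such an automaton.
\end{defn}

\begin{thm}[\'Swi\c{a}tkowski {\cite[Theorem~1.1]{Sw}}]\label{thm:sw}
  Let $G$ act geometrically on a connected graph, and let
  $\mathcal P$ be a regular set of paths with endpoints in one orbit
  $Gv_0$ that joins every ordered pair of points of this orbit.
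  Suppose there is a $k$ such that, for all $\ell\geq1$, paths in
  $\mathcal P$ that start within $\ell$ and end within $\ell$ of each
  other $k\ell$-fellow travel.  Then $G$ is biautomatic.
\end{thm}

For geodesics it is enough to bound the Hausdorff distance, by the
following consequence of the triangle inequality
\cite[Proposition~3.3]{LeMc}.

\begin{prop}[Synchronizing geodesics]\label{prop:sync}
  Geodesics that start within $\ell$ of each other and have Hausdorff
  distance at most $k$ $(2k+\ell)$-fellow travel.
\end{prop}

\section{Gradients}\label{sec:gradients}

This section takes place in the link of a single vertex.  The
definition below lists the local properties that the functions
$D(o,\cdot)$ will turn out to have.

\begin{defn}[Gradients]
  Assign to each direction $a$ at a vertex a \emph{slope}
  $\delta(a)\in\{-2,-1,0,1,2\}$, and select a family of steps called
  \emph{descents}.  A direction is \emph{down}, \emph{level} or
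  \emph{up} according to the sign of its slope.  It is \emph{steep} if
  its slope is $\pm2$ and \emph{gentle} if its slope is $\pm1$.  The
  union $M$ of the descents is the \emph{front}.  These data form a
  \emph{gradient} if the following hold.
  \begin{itemize}
  \item[(G1)] They are of at least one of three types.
    \begin{itemize}
    \item \emph{Trivial}: all slopes are $2$ and there are no descents.
    \item \emph{Cubical}: the down directions form a step, the
      descents are the subsets of this step that contain a fixed
      nonempty subset $Z$, and a down direction $m$ is steep iff
      $Z=\{m\}$.
    \item \emph{Simplicial}: steep down directions exist, each of them
      is $\sim$ to every other down direction, and the descents are
      the sets $\{m\}$ with $m$ steep and down.
    \end{itemize}
  \item[(G2)] Every level direction is $\sim$ to a steep down
    direction or is $\perp M$.
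  \item[(G3)] No up direction is $\sim$ to a steep down direction.  An
    up direction is gentle iff it is $\sim$ to a down direction or
    $\perp$ to a descent.
  \end{itemize}
\end{defn}

Each member of $M$ is adjacent to every other down direction, and
$\{m\}$ is a descent iff $m$ is steep and down.  If two down
directions span a square then the gradient is cubical, and if they
span a triangle then it is simplicial.

\begin{exmp}[A square and a triangle]
  The values of $D(o,\cdot)$ around a square with a corner at $o$ are
  $0,2,3,2$.  At the far corner there are two gentle down directions,
  and together they form the only descent.  If a triangle is attached
  to a side at this corner, its new vertex has value $4$.  The
  gradient there is simplicial, with one steep and one gentle down
  direction.
\end{exmp}

The following estimate is what allows Lemma~\ref{lem:cycles} to be
applied.

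\begin{lem}[Paths in the link]\label{lem:paths}
  Distinct directions $x$ and $y$ of slope at most $1$ are joined by a
  path of weight at most $\delta(x)+\delta(y)+6$ whose interior
  vertices are down.  If neither $x$ nor $y$ is down, the path can be
  chosen to have an interior vertex.
\end{lem}

\begin{proof}
  We construct a walk, allowing $x=y$, and then erase its loops.  If
  an endpoint is $\sim$ to a direction whose slope is smaller by $2$,
  we move to that direction, using weight $2$ and lowering the bound
  by $2$.  By (G2) and (G3) we may therefore assume that a level
  endpoint is $\perp M$ and an up endpoint is $\perp$ to a descent.
  Assume also that $\delta(x)\geq\delta(y)$.

  Suppose $x$ is down and $x\neq y$.  If both are steep then
  $x\sim y$.  If only $y$ is steep they are adjacent.  If both are
  gentle, then $x\perp y$ or both are $\sim$ to a steep down
  direction.  The weights are at most $2$, $3$ and $4$.

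  Suppose $x$ is level.  The weight is $3$ if $y\in M$.  Passing
  through $M$, it is $3+2$ if $y$ is a down direction outside $M$,
  which is necessarily gentle, and $3+3$ if $y$ is level.

  Suppose $x$ is up and $\perp$ to the descent $A$.  We pass through
  $A$.  A steep down $y$ lies in $A$ or is $\sim$ to its only member,
  giving weight at most $5$.  Any other $y$ that is down or level is
  reached with weight at most $6$.  If $y$ is up and $\perp$ to the
  descent $A'$, then $A$ and $A'$ meet or are singletons joined by a
  short edge, and the weight is at most $8$.
\end{proof}

\begin{lem}[Square corners]\label{lem:square}
  Let $c\perp b$ with $\delta(c)\in\{0,1\}$ and $\delta(b)\leq1$.
  Then $c$ is not $\sim$ to any direction of slope $\delta(c)-2$.  In
  particular $c\perp M$ if $c$ is level.  Moreover there is a descent
  $A$ with $c\perp A$ such that $b\in A$ if $b$ is down and $b\perp A$
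  otherwise.
\end{lem}

\begin{proof}
  If $c\sim g$ with $\delta(g)=\delta(c)-2$, Lemma~\ref{lem:paths}
  joins $g$ to $b$ with weight at most $6$, avoiding $c$.  Adding $c$
  gives a mixed cycle of weight at most $11$, which is impossible.  So
  $c$ is $\perp$ to a descent $A$, by (G2) or (G3).

  If $b$ is down and not in $A$, it is adjacent to all of $A$, and
  $b\perp A$ because $3$-cycles are pure.  The gradient is then
  cubical and $A\cup\{b\}$ is a descent.  If $b$ is not down, then by
  symmetry it is $\perp$ to a descent $A'$.  In the cubical case use
  $Z$.  In the simplicial case $A=A'$, since otherwise there is a
  mixed $4$-cycle.
\end{proof}

\begin{lem}[Triangle corners]\label{lem:triangle}
  Let $a\sim b$.
  \begin{enumerate}
  \item If both slopes lie in $\{0,1\}$, some down direction is $\sim$
    to both.
  \item If both slopes lie in $\{-1,0\}$, then $a,b\notin M$ and some
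    steep down direction is $\sim$ to both.
  \end{enumerate}
\end{lem}

\begin{proof}
  For (1), Lemma~\ref{lem:paths} gives a cycle of weight at most $10$
  through the edge $ab$ whose other vertices are down.  Its edges are
  short, and cutting along short diagonals reduces it to a $3$-cycle.

  For (2), suppose $a\in M$.  Since $a$ is gentle the gradient is
  cubical, so $b$ is level.  By (G2) it is $\sim$ to a steep down
  direction $m$, and $a,b,m$ is a mixed $3$-cycle.  Thus
  $a,b\notin M$, and each of them is either $\sim$ to a steep down
  direction or $\perp M$.  Choose corresponding neighbors of $a$ and
  $b$ in $M$.  These are equal or adjacent, so we get a cycle with at
  most four edges, one of them short.  All of its edges are then
  short, so both neighbors are steep, and one of them is $\sim$ to $a$
  and $b$ by Lemma~\ref{lem:cycles}.
\end{proof}

\begin{defn}[Inner and outer neighbors]
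  Let $c$ be steep and up.  An \emph{inner neighbor} of $c$ is a level
  direction $\sim c$ or a down direction $\perp c$.  An \emph{outer
    neighbor} is a gentle up direction $\sim c$ or a level direction
  $\perp c$.
\end{defn}

\begin{lem}[Steep directions]\label{lem:steep}
  An inner neighbor of $c$ is adjacent to every other inner or outer
  neighbor.  Consequently, if $c$ has an inner neighbor, its inner and
  outer neighbors are all $\sim c$ or all $\perp c$.
\end{lem}

\begin{proof}
  A down direction $\perp c$ is gentle by (G3).  So the edge from $c$
  to $x$ has weight $2-\delta(x)$ if $x$ is an inner neighbor and
  $3-\delta(x)$ if it is an outer one.  Join the two given neighbors
  by a path as in Lemma~\ref{lem:paths} with as few edges as possible.
  Adding $c$ gives a cycle of weight at most $11$.  If the neighbors
  are not adjacent, this cycle has at least four edges, and so it has
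  a short diagonal.  A diagonal at $c$ contradicts (G3), and any other
  diagonal shortens the path.  The last assertion holds because
  $3$-cycles are pure.
\end{proof}

\section{Developments}\label{sec:dev}

To show that $D(o,\cdot)$ has a gradient at every vertex, we rebuild
$X$ outwards from $o$.  Constructing a universal cover one sphere at a
time is a standard method in combinatorial nonpositive curvature
\cite{JaSw,Os,BCCGO}.  Here the spheres are those of the metric $D$.

\begin{defn}[Developments]
  A \emph{development of height $n$} consists of a graph $B$, an
  immersion $\pi$ of $B$ into the $1$-skeleton of $X$, and, for each
  vertex $v$ of $B$, a \emph{height} $\ph(v)\in\{0,\dots,n\}$ and a
  gradient at $\pi(v)$.  Exactly one vertex has height $0$, and it is
  the only one whose gradient is trivial.  We regard directions at
  $\pi(v)$ as directions at $v$, and write $va$ for the endpoint of
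  the lift of $a$ when there is one.  We require the following at
  every $v$.
  \begin{itemize}
  \item[(D1)] A direction $a$ lifts iff $\ph(v)+\delta(a)\leq n$, and
    then $\ph(va)=\ph(v)+\delta(a)$.
  \item[(D2)] If $a\sim b$ and both lift, then $b-a$ lifts to an edge
    from $va$ to $vb$.
  \item[(D3)] If $a\perp b$ and $a$ lifts, then the slopes of $b$ at
    $v$ and at $va$ have the same sign (or are both $0$).  If neither
    $a$ nor $b$ is up, then $vab=vba$.
  \item[(D4)] If $A$ is a step of down directions, then
    $\ph(v)-\ph(vA)$ is $\size A+1$ when $A$ is a descent and
    $\size A$ otherwise.
  \end{itemize}
  By (D3), the whole $1$-skeleton of the cube spanned by a step with
  no up direction lifts.  In particular $vA$ makes sense in (D4).
\end{defn}

\begin{lem}[Parallel slopes]\label{lem:parallel}
  Let $y$ be a vertex in a development of height $n$.
  \begin{enumerate}
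  \item If $a\perp b$ with $a$ level and $b$ up, then $b$ has the same
    slope at $y$ and $ya$.
  \item Let $A$ be a step of up directions.  Put $\epsilon=1$ if one
    of them is steep and $\epsilon=0$ otherwise.  If
    $\ph(y)+\size A+\epsilon\leq n$, then the cube spanned by $A$
    lifts and $\ph(yA)=\ph(y)+\size A+\epsilon$.  An up direction
    $b\perp A$ is then steep at $yA$ iff it is steep at $y$ and
    $\epsilon=0$.
  \end{enumerate}
\end{lem}

\begin{proof}
  For (1), suppose $b$ is gentle at $y$.  By Lemma~\ref{lem:square}
  some descent at $y$ is $\perp$ to $a$ and $b$.  By (D3) and (D4) it
  is also a descent at $ya$, so $b$ is gentle there.  The converse is
  symmetric.

  For (2) we may cross the directions of $A$ one at a time, so it is
  enough to prove the last assertion for $A=\{a\}$.  If $a$ is steep,
  then $b$ is $\perp$ to the descent $\{\bar a\}$ at $ya$ and is
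  gentle there.  If $a$ and $b$ are gentle, both are $\perp$ to a
  descent $C$ at $y$, and $b$ is $\perp$ to the descent
  $C\cup\{\bar a\}$ at $ya$.  Finally, suppose $a$ is gentle and $b$
  is gentle at $ya$.  By Lemma~\ref{lem:square} there is a descent $C$
  at $ya$ with $\bar a\in C$ and $b\perp C$.  Then
  $C\setminus\{\bar a\}$ is a descent at $y$, so $b$ is gentle at $y$.
\end{proof}

\begin{prop}[Extending developments]\label{prop:extend}
  Every development of height $n-1$ extends to one of height $n$.
\end{prop}

\begin{proof}
  A \emph{stub} is a pair $(u,c)$ where $c$ is a direction at $u$ with
  $\ph(u)+\delta(c)=n$.  It is steep if $\ph(u)=n-2$ and gentle if
  $\ph(u)=n-1$.  We sort the stubs into classes called \emph{caps},
  each of which will receive a common endpoint.  Let $N(u,c)$ be the
  set of down directions at $u$ that are $\perp c$.  Its members are
  pairwise adjacent, by Lemma~\ref{lem:steep} if $c$ is steep, and
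  because Lemma~\ref{lem:square} places them in the front if $c$ is
  gentle.  So $N(u,c)$ is empty or a step.

  \smallskip\noindent\emph{Cubical caps.}
  Consider pairs $(y,A)$ such that
  \begin{itemize}
  \item[($*$)] $A$ is a step of up directions at $y$, at least one of
    which is steep, no down direction at $y$ is $\perp A$, and
    $\ph(y)+\size A+1=n$.
  \end{itemize}
  When $\size A=1$ these are just the steep stubs with $N$ empty.
  When $\size A\geq2$, Lemma~\ref{lem:parallel} shows that
  $(y(A\setminus\{c\}),c)$ is a stub for each $c\in A$, and these
  stubs form a \emph{cubical cap}.  The set $N$ of such a stub
  contains the reverse of $A\setminus\{c\}$.  Being a step, it
  contains nothing else, by ($*$) and (D3).  So each stub of the cap
  determines $(y,A)$.

  Conversely, let $N=N(u,c)$ be nonempty, and put $y=uN$ and
  $A=\bar N\cup\{c\}$.  If $c$ is steep, then $N$ is not a descent by
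  (G3), and $c$ is steep at $y$ by Lemma~\ref{lem:parallel}.  If $c$
  is gentle, then $N$ is a descent by Lemma~\ref{lem:square} and (G1),
  and $\bar N$ contains a steep direction by Lemma~\ref{lem:parallel}.
  In both cases (D3) and (D4) give the rest of ($*$).  Thus the
  cubical caps partition the stubs with $N$ nonempty.

  \smallskip\noindent\emph{Simplicial caps.}
  Let $(y,c)$ be a steep stub and let $e\sim c$.  By (G3), $e$ is not
  down.  If $\delta(e)\leq1$, then $e$ lifts, and by (D2) the
  direction $c-e$ does not lift at $ye$.  So $(ye,c-e)$ is a steep
  stub if $e$ is level and, by (G3), a gentle stub if $e$ is up.  In
  either case Lemmas~\ref{lem:square} and~\ref{lem:steep} show that
  $N(y,c)$ and $N(ye,c-e)$ are empty.  The \emph{simplicial cap} of a
  steep stub $(y,c)$ with $N(y,c)$ empty consists of $(y,c)$ and all
  of these stubs $(ye,c-e)$.

  If $e'\sim c$ is level, then by Lemma~\ref{lem:steep} it spans a
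  tetrahedron with $c$ and any other such $e$.  By (D2) the cap of
  $(y,c)$ is then contained in the cap of $(ye',c-e')$, and by
  symmetry they are equal.  So each steep stub with $N$ empty lies in
  exactly one cap.

  Now let $(u,c)$ be a gentle stub with $N(u,c)$ empty.  By (G3) there
  is a gentle down direction $g\sim c$.  By (D2), $(ug,c-g)$ is a
  steep stub, and its cap contains $(u,c)$.  Every cap containing
  $(u,c)$ arises in this way.  If $g'$ is a second choice, then
  $g\not\perp g'$, so the gradient at $u$ is simplicial.  For $m$
  steep and down, the cycle $c,g,m,g'$ has a short diagonal, and by
  (G3) it is $gg'$.  Hence $(ug',c-g')$ lies in the cap of $(ug,c-g)$.
  Thus the simplicial caps partition the stubs with $N$ empty.

  \smallskip\noindent\emph{The new graph.}
  The stubs of a cap arrive at one vertex of $X$ along distinct
  directions.  Add a vertex of height $n$ over it, and turn the stubs
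  into edges ending there.  Then add two kinds of edges between new
  vertices, adding an edge only once if it is described several times.
  \begin{itemize}
  \item[(a)] If $(y,c)$ and $(y,e)$ are steep stubs with $c\sim e$,
    join their endpoints by a lift of $e-c$.
  \item[(b)] If $(y,A)$ satisfies ($*$) and $e\perp A$ is level at
    $y$, join the new vertices of $(y,A)$ and $(ye,A)$ by a lift of
    $e$.
  \end{itemize}
  In (b), the pair $(ye,A)$ does satisfy ($*$).  The slopes in $A$ are
  unchanged by Lemma~\ref{lem:parallel}.  A down direction $\perp A$
  at $ye$ would be $\perp\bar e$ by Lemma~\ref{lem:steep}, and so
  would give one at $y$.

  We check that no direction lifts twice at a new vertex $w$.  Suppose
  $w$ meets an edge of kind (b).  Then $w$ determines $(y,A)$, because
  for $A=\{c\}$ Lemma~\ref{lem:steep} leaves no other steep stub in
  the cap.  So the direction of this edge determines its other end.
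  This direction is $\perp\bar A$, while the edges at $w$ not of kind
  (b) lie in $\bar A$ or are $\sim$ to a member of it.  Next consider
  an edge of kind (a), with direction $e-c$ at the end $w$ of $(y,c)$.
  It differs from the reversed stubs at $w$, since those that are
  $\sim\bar c$ have the form $e'-c$ with $\delta(e')\leq1$.  If the
  same direction arises from a second steep stub ending at $w$, then
  purity forces the cap to be simplicial, the second stub is
  $(ye',c-e')$ with $e'$ level, and $c,e,e'$ span a tetrahedron.  The
  second description leads to the end of $(ye',e-e')$, which lies in
  the cap of $(y,e)$.  So it describes the same edge, and $\pi$ is
  still an immersion.

  \smallskip\noindent\emph{The new gradients.}
  At a new vertex, define the slopes of the directions that lift by
  (D1) and the descents by (D4).  Declare the other directions to be
  up, and gentle or steep according to (G3).  A simplicial cap gives
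  the simplicial type in (G1).  By Lemma~\ref{lem:parallel}, a cubical
  cap $(y,A)$ gives the cubical type, with front $\bar A$ and with $Z$
  the reverses of the steep members of $A$.  The edges (a) and (b) are
  the two alternatives in (G2).  Every direction $\sim$ to a steep
  down direction has been lifted, which completes (G3).  Conditions
  (D1) and (D4) now hold everywhere.

  \smallskip\noindent\emph{Condition (D2).}
  Let $a\sim b$ lift at $v$, where we may assume that $a$ lifts to a
  new edge.  If $\ph(v)=n-2$, the triangle closes by construction.
  Thus every triangle at a vertex of height $n-2$ closes.  This also
  covers the cases in which $va$ or $vb$ has height $n-2$.  In the
  remaining cases, by (G3), either $\ph(v)=n-1$ and both slopes lie in
  $\{0,1\}$, or $\ph(v)=n$ and both lie in $\{-1,0\}$.
  Lemma~\ref{lem:triangle} and (G3) then give $g\sim a,b$ with
  $\ph(vg)=n-2$.  The three faces at $vg$ of the tetrahedron spanned
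  by $a,b,g$ close, and hence so does the fourth.

  \smallskip\noindent\emph{Condition (D3).}
  First let $(u,c)$ be a stub ending at $w$, and let $b\perp c$.  If
  $b$ is down at $u$, the square belongs to the cube of a cubical cap,
  so it closes and $b$ is down at $w$.  If $b$ is level at $u$, then
  Lemmas~\ref{lem:square} and~\ref{lem:steep} show that
  $b\perp N(u,c)$, and that $N(u,c)$ is nonempty if $c$ is gentle.  So
  $b$ gives an edge of kind (b) at $w$, which closes the square.
  Conversely, if $b$ is down at $w$, then the cap is cubical and $b$
  is down at $u$.  If $b$ is level at $w$, then Lemma~\ref{lem:square}
  at $w$ shows that it is of kind (b) and that $\bar c$ is in the
  front, so $b$ is level at $u$.

  Now let $a$ be level at a new vertex $w$, and let $b\perp a$ be down
  or level.  By Lemma~\ref{lem:square}, $a$ is of kind (b), running
  from $(y,A)$ to $(ya,A)$, and $b$ is in $\bar A$ or is also of kind
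  (b).  The first case was just treated.  In the second, $a$ and $b$
  span a closed square of level edges at $y$, and the edges of kind
  (b) above it form a closed square at $w$.  In both cases $b$ has the
  same sign at $wa$.  Exchanging $w$ and $wa$ completes the proof.
\end{proof}

\begin{thm}[Distance functions]\label{thm:distance}
  Let $o$ be a vertex of $X$ and put $\ph=D(o,\cdot)$.  At a vertex
  $v$ put $\delta(a)=\ph(va)-\ph(v)$, and call a step $A$ a descent if
  $\ph(v)-\ph(vA)=\size A+1$.  These data form a gradient, which is
  trivial only at $o$.  Conditions \textup{(D3)}, \textup{(D4)} and
  Lemma~\ref{lem:parallel} hold in $X$ with no bound on the heights.
\end{thm}

\begin{proof}
  A single vertex over $o$ is a development of height $0$.  Extend it
  repeatedly and take the union.  This graph is connected, since
  descents lead to the vertex of height $0$, and by (D1) it covers the
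  $1$-skeleton of $X$.  Triangles lift to closed paths by (D2).  So do
  squares, since by (D3) we can move to a corner where neither side is
  up.  As $X$ is simply connected, the covering is an isomorphism.

  Following descents shows that $D(o,v)$ is at most the height of $v$.
  By (D3) and (D4), a step with $j$ down directions lowers the height
  by at most $j+1$.  This gives the opposite inequality, and shows
  that the two meanings of descent agree.
\end{proof}

Since $o$ is arbitrary and $\ph(oA)=\size A+1$, the corners of each
cell are distinct.  Two edges from $o$ to the same vertex would span a
triangle by (G1), and its third side would be a loop.  So there are no
multiple edges, and we may identify simplices with their vertex sets.

\section{Normal geodesics}\label{sec:normal}

Fix a vertex $o$, let $\ph=D(o,\cdot)$, and write $M(v)$ for the front
at $v$.  The next proposition plays the role of the first move theorem
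\cite[Theorem~7.3]{LeMc}.  As in \cite{JaSw}, it moves simplices and
not only vertices.

\begin{defn}[Level simplices]
  A simplex $\sigma$ of $X$ is \emph{level} if $\ph$ is constant on its
  vertices.  Given $v\in\sigma$, let $M_v(\sigma)$ be the set of
  members of $M(v)$ that are adjacent to every edge of $\sigma$ at
  $v$.  By flagness $\sigma$ and $M_v(\sigma)$ span a cell.
\end{defn}

\begin{prop}[First move]\label{prop:first}
  Let $\sigma\neq\{o\}$ be a level simplex and let $v\in\sigma$.  Then
  $M_v(\sigma)$ is nonempty, and exactly one of the following holds.
  \begin{enumerate}
  \item $\sigma=\{v\}$ and $M(v)$ is a step with at least two members.
  \item $\sigma$ is an edge $e$ with $e\perp M(v)$, and $M(v)=M(ve)$ is
    a step.
  \item The members of $M_v(\sigma)$ are steep and span a simplex with
    $\sigma$.
  \end{enumerate}
  In the cell spanned by $\sigma$ and $M_v(\sigma)$, the face opposite
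  to $\sigma$ is a level simplex that does not depend on $v$.
\end{prop}

\begin{proof}
  If $\sigma=\{v\}$, then (1) or (3) holds by (G1).  Suppose an edge
  $e$ of $\sigma$ at $v$ is $\perp M(v)$.  Then $M(v)$ is a step by
  purity, and $\sigma=e$ by Lemma~\ref{lem:triangle}(2).  By (D3),
  $M(v)$ is a descent at $ve$.  So $\bar e\perp M(ve)$ by
  Lemma~\ref{lem:square}, and $M(v)=M(ve)$ by symmetry.

  Otherwise, for each edge $e$ of $\sigma$ at $v$, the set $S_e$ of
  steep down directions $\sim e$ is nonempty by (G2).  If
  $m\in S_e\setminus S_{e'}$ and $m'\in S_{e'}\setminus S_e$, the
  cycle $e,m,m',e'$ has no short diagonal.  So these sets are nested
  and their intersection is nonempty.  It equals $M_v(\sigma)$ by (G1)
  and purity.  In case (3) the opposite face consists of all vertices
  of height $\ph(\sigma)-2$ that span a simplex with $\sigma$, so it
  does not depend on $v$.
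\end{proof}

\begin{defn}[Normal geodesics]\label{def:normal}
  In the three cases above we call $\sigma$ \emph{cubical}, a
  \emph{rung}, and \emph{simplicial}, and we denote the opposite face
  by $p(\sigma)$.  The \emph{trajectory} of $\sigma$ is the sequence
  $\sigma,p(\sigma),p^2(\sigma),\dots,\{o\}$.  Given a vertex $x$,
  start at $v_0=x$ and move from $v_i\in p^i(x)$ to
  $v_{i+1}\in p^{i+1}(x)$ along the step $M(v_i)$ if $p^i(x)$ is
  cubical or a rung, and along any edge to $p^{i+1}(x)$ if it is
  simplicial.  Every move is a descent, so this is a geodesic in
  $\Gamma$.  Its reverse is a \emph{normal geodesic} from $o$ to $x$.
\end{defn}

The construction is invariant under all automorphisms of $X$.  In a
cube complex the trajectories are the normal cube paths towards $o$,
and in a systolic complex they are the directed geodesics.  In a
triangle-square complex, a run of rungs together with the triangles at
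its ends is a triangle-square-triangle move of \cite{LeMc}.

\begin{cor}[Contractibility]\label{cor:contractible}
  The complex $X$ is contractible.
\end{cor}

\begin{proof}
  Two level directions never span a square.  If they did, then by
  Lemma~\ref{lem:square} and (D3) they could be carried along descents
  all the way to $o$, where nothing is level.  By (D3) the highest
  vertices of any cell therefore form a level simplex, its \emph{top}.
  The cells with top $\sigma\neq\{o\}$ correspond to the possibly
  empty sets of pairwise adjacent down directions at $v\in\sigma$ that
  are adjacent to all edges of $\sigma$ at $v$.  A fixed
  $m\in M_v(\sigma)$ is adjacent to every other down direction, so
  adding and removing $m$ pairs off these cells.  Attach the cells of
  $X$ in order of the height of the top, then the dimension of the
  top, and then the dimension of the pair.  This builds $X$ from $o$
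  by elementary expansions.
\end{proof}

\section{Fellow traveling}\label{sec:ft}

Let $d\geq2$ bound the dimensions of the cubes of $X$ and put
$\lambda=d+1$.  Vertices in a common cell are within $\lambda$ of each
other.  The distance between two trajectories means the Hausdorff
distance between their vertex sets.  We first keep $o$ fixed.

\begin{defn}[Overlying]
  A level simplex $\sigma$ \emph{overlies} a level simplex $\tau$ if
  $\ph(\sigma)>\ph(\tau)$ and either $\sigma\cup\tau$ spans a simplex,
  or $\sigma=\{v\}$ and $\tau=\{vA\}$ for a step $A$ of down
  directions.
\end{defn}

\begin{lem}[Moving the higher simplex]\label{lem:over}
  If $\sigma$ overlies $\tau$, then either
  \begin{enumerate}
  \item $\sigma=\{v\}$ is cubical and $\tau=\{vA\}$ with
    $A\subseteq M(v)$, or
  \item $\sigma$ is simplicial and $\sigma\cup\tau\cup p(\sigma)$
    spans a simplex.
  \end{enumerate}
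  In both cases $\tau$ is contained in $p(\sigma)$ or overlies it.
\end{lem}

\begin{proof}
  If $\sigma=\{v\}$ and $\tau=\{vA\}$ with $\size A\geq2$, then (1)
  holds by (G1).  So assume that $\sigma\cup\tau$ spans a simplex, and
  let $T$ be the set of directions from some $v\in\sigma$ to $\tau$.
  If they are steep, then $T\subseteq M_v(\sigma)$ and $\sigma$ is not
  a rung.  We get (1) if $\sigma$ is cubical, and (2) with
  $\tau\subseteq p(\sigma)$ if it is simplicial.

  Suppose they are gentle.  If $T$ meets $M(v)$, then $\sigma$ and
  $\tau$ are vertices by Lemma~\ref{lem:triangle}(2), and (1) holds.
  Otherwise the gradient at $v$ is simplicial and $g\sim m$ for all
  $g\in T$ and $m\in M(v)$.  Then $\sigma$ is not cubical.  It is not
  a rung either, as it would form a mixed $3$-cycle with $g$ and $m$.
  Flagness gives (2), and $\tau$ overlies $p(\sigma)$.

  Finally, in case (1) the directions of $M(v)\setminus A$ are down at
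  $vA$ and lead to $p(\sigma)$.
\end{proof}

\begin{prop}[One basepoint]\label{prop:one}
  If one of two level simplices contains or overlies the other, then
  their trajectories are within $\lambda$ of each other.
\end{prop}

\begin{proof}
  Such a pair lies in a cell.  It is therefore enough to show that,
  unless both simplices are $\{o\}$, applying $p$ to one or both of
  them gives another such pair.  If $\sigma$ overlies $\tau$, use
  Lemma~\ref{lem:over}.  Suppose $\sigma\subseteq\tau$.  If
  $\sigma=\tau$ or $\tau$ is a rung, then $p(\sigma)\subseteq
  p(\tau)$.  Otherwise $\tau$ is simplicial and $\sigma$ overlies
  $p(\tau)$.
\end{proof}

Next we move the basepoint across an edge $oo'$.  We do so in four
stages with the help of two auxiliary cells; attaching a triangle to
an edge for a similar purpose is a device from
\cite[Lemma~6.4]{LeMc}.

\begin{defn}[Intermediate basepoints]
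  Form $X^+$ by attaching a new triangle $oo'r$ and a new square
  $oo'q'q$ to $X$ along $oo'$.  The old links only gain leaves, so all
  our results apply to $X^+$.  Distances between vertices of $X$ do
  not change, and neither do their trajectories towards $o$ or $o'$.
  For vertices $x$ of $X$ put
  \[ \ph_s(x)=\min\{D(o,x),\,D(o',x)+s\}. \]
  For $s=2,1,0,-1,-2$ this is, up to an additive constant, the
  distance from $o,q,r,q',o'$ respectively.
\end{defn}

Fix consecutive functions $\ph=\ph_s$ and $\ph'=\ph_{s+1}$, and use
primes for the objects defined by $\ph'$.  The difference $\ph'-\ph$
takes only the values $0$ and $1$ on $X$.  Let $V_0$ and $V_1$ be the
corresponding sets of vertices.  Replacing $(\ph,\ph')$ by
$(\ph',\ph+1)$ exchanges these sets, so the situation is symmetric.

Call a simplex of $X$ \emph{remote} if it contains neither $o$ nor
$o'$.  All cells meeting a remote simplex lie in $X$.  Since a step
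$A$ lowers $\ph'$ by at most $\size A+1$, we have:
\begin{itemize}
\item[($\dagger$)] A $\ph$-descent at a remote vertex of $V_1$ is a
  $\ph'$-descent and ends in $V_1$.  Symmetrically, a $\ph'$-descent
  at a remote vertex of $V_0$ is a $\ph$-descent and ends in $V_0$.
\end{itemize}
Thus $p$ keeps remote simplices in $V_1$ and $p'$ keeps them in $V_0$.
We show that once the two trajectories separate, they run side by side
along the border between these sets.

\begin{defn}[Straddling pairs]
  Level simplices $\sigma\subseteq V_1$ and $\tau\subseteq V_0$ form a
  \emph{straddling pair} if $\sigma\cup\tau$ spans a simplex, or if
  they are vertices joined by a step whose directions, seen from one
  of its ends, are down for both $\ph$ and $\ph'$.
\end{defn}

\begin{lem}[Straddling persists]\label{lem:straddle}
  If $(\sigma,\tau)$ is a straddling pair of remote simplices, then
  one of $(p(\sigma),\tau)$, $(\sigma,p'(\tau))$ and
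  $(p(\sigma),p'(\tau))$ is a straddling pair.
\end{lem}

\begin{proof}
  The symmetry replaces $k=\ph(\sigma)-\ph(\tau)$ by $-k-1$, so we may
  assume $k\geq0$.  If $k>0$, apply Lemma~\ref{lem:over} to $\ph$.  In
  its case (2), $p(\sigma)\cup\tau$ spans a simplex.  In its case (1),
  the step $M(v)\setminus A$ joins $\tau$ to $p(\sigma)$, and its
  directions are down for both functions by ($\dagger$) and (D3).

  Let $k=0$.  Then $\rho=\sigma\cup\tau$ is a level simplex for $\ph$.
  Fix $v\in\sigma$ and let $T$ be the set of directions from $v$ to
  $\tau$.  They are gentle and down for $\ph'$.

  Suppose $\rho$ is simplicial for $\ph$, and take $m\in M_v(\rho)$.
  By ($\dagger$), $m$ is down for $\ph'$, and it is $\sim$ to the
  members of $T$.  So the gradient of $\ph'$ at $v$ is simplicial.  By
  ($\dagger$) again, each $\ph$-descent at $v$ is a single direction
  that is $\sim$ to all of $T$.  Hence $\sigma$ is not cubical.  It is
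  not a rung, because its edges at $v$ are $\sim m$.  So it is
  simplicial and $p(\sigma)\cup\tau$ spans a simplex.

  Suppose instead that $\rho$ is a rung for $\ph$, with $T=\{e\}$.  By
  ($\dagger$) we have $M'(ve)\subseteq M(ve)=M(v)$.  On the other
  hand, $M(v)$ is a $\ph'$-descent at $v$ and $e\perp M(v)$, so
  $M(v)\cup\{e\}$ is one as well.  Since $e$ is gentle for $\ph'$, it
  follows that $M(v)$ is a $\ph'$-descent at $ve$.  Thus
  $M'(ve)=M(v)$, and $p(\sigma)$ and $p'(\tau)$ are the two ends of
  the edge $p(\rho)$.
\end{proof}

\begin{prop}[Two basepoints]\label{prop:two}
  The trajectories of a vertex of $X$ under $p$ and under $p'$ are
  within $7\lambda$ of each other.
\end{prop}

\begin{proof}
  Suppose that a $p$-trajectory and a $p'$-trajectory start in a
  common cell containing $o$ or $o'$.  Each stays within $\lambda+3$
  of its basepoint, and the basepoints are within $4$ of each other.
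  So the trajectories are within $\lambda+7\leq4\lambda$.  By
  Lemma~\ref{lem:straddle} the bound $4\lambda$ also holds for the
  trajectories of a straddling pair.

  It therefore suffices to treat a remote simplex $\sigma$, level for
  both functions, with $p(\sigma)\neq p'(\sigma)$.  By symmetry assume
  $\sigma\subseteq V_1$, and let $v\in\sigma$.  Then $M(v)\neq M'(v)$.
  A $\ph'$-descent at $v$ that ends in $V_1$ is a $\ph$-descent, so by
  ($\dagger$) some $\ph'$-descent $A$ at $v$ ends in $V_0$.  If
  $va\in V_0$ for some $a\in A$, put $z=va$.  Otherwise all members of
  $A$ are down for both functions, and we put $z=vA$.  In both cases
  $(v,z)$ is a straddling pair and $v$ overlies $z$ for $\ph'$.

  Now compare, in turn, the $p$-trajectories of $\sigma$ and $v$ and
  the $p'$-trajectories of $z$, $v$ and $\sigma$.  By
  Proposition~\ref{prop:one} and the first paragraph, the successive
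  distances are at most $\lambda$, $4\lambda$, $\lambda$ and
  $\lambda$.
\end{proof}

\begin{thm}[Uniform fellow traveling]\label{thm:ft}
  For $\ell\geq1$, normal geodesics that start within $\ell$ and end
  within $\ell$ of each other $65(d+1)\ell$-fellow travel in $\Gamma$.
\end{thm}

\begin{proof}
  Consider normal geodesics from $o$ to $x$ and from $o'$ to $x'$,
  where $o,o'$ are equal or joined by an edge of $X$, and likewise
  $x,x'$.  Either one of $x,x'$ overlies the other, or both lie in a
  level simplex.  So their trajectories towards $o$ are within
  $2\lambda$ by Proposition~\ref{prop:one}.  Four applications of
  Proposition~\ref{prop:two} show that the trajectories of $x'$
  towards $o$ and $o'$ are within $28\lambda$.  Each normal geodesic
  is within $\lambda$ of its trajectory, so the two geodesics have
  Hausdorff distance at most $32\lambda$.  By
  Proposition~\ref{prop:sync} they fellow travel with constant
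  $64\lambda+2\leq65\lambda$.  The general case follows because
  vertices within $\ell$ of each other are joined by a path of at most
  $\ell$ edges of $X$.
\end{proof}

\begin{rem}[The change of metric is needed]\label{rem:weights}
  Take a triangulated planar rhombus with sides of length $n$ and
  angles $\frac{\pi}{3}$ and $\frac{2\pi}{3}$.  Attach a row of $n$
  squares to each side, and fill the gap at each obtuse corner with a
  triangle.  The result is a $\cat(0)$ disc, a two-sided version of
  the example in \cite[Proposition~9.3]{LeMc}.  Around each obtuse
  corner there is a path of $2n+1$ edges along the outer sides of two
  rows and the added triangle.  Only one of its edges lies in a
  triangle, and no two lie in a square.  None of the moves of
  \cite{LeMc} applies to it, so by \cite[Theorem~5.9]{LeMc} it is the
  only $1$-skeleton geodesic between its ends.  These two paths start
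  and end within two edges of each other, yet their distance grows
  linearly with $n$.  So no choice of $1$-skeleton geodesics satisfies
  a uniform bound like that of Theorem~\ref{thm:ft}.
\end{rem}

\section{Establishing biautomaticity}\label{sec:final}

It remains to recognize normal geodesics with a finite amount of
memory.  Gradients serve here in the way that Cannon's cone types
serve for hyperbolic groups \cite{Ca}.

\begin{lem}[Propagating gradients]\label{lem:propagate}
  Let $A$ be a step at $y$ and let $w=yA$.  The gradient of
  $D(o,\cdot)$ at $y$ determines whether $\bar A$ is a descent at $w$.
  When it is, the gradient at $y$ also determines the gradient at $w$,
  independently of $o$.
\end{lem}

\begin{proof}
  By (D3) and Lemma~\ref{lem:parallel}, $\bar A$ is a descent iff the
  members of $A$ are up and one of them is steep.  Assume so.  By (D3)
  we know the signs of all directions $\perp\bar A$ at $w$.  Let $R$
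  be the set of those that are down.  If $\size A+\size R\geq2$, the
  gradient at $w$ is cubical with front $\bar A\cup R$, and by (D4)
  its set $Z$ consists of the reverses of the steep members of $A$.
  Otherwise $A=\{c\}$ and the gradient is simplicial.  The down
  directions other than $\bar c$ are then among the directions $e-c$
  with $e\sim c$, and these have slopes $\delta(e)-2$.

  In both cases we know the descents and the negative slopes at $w$.
  By (G2) and (G3), a direction that is not down is level if it is
  $\sim$ to a steep down direction, and every other level direction is
  $\perp\bar A$.  So the level directions are known, and (G3) gives
  the remaining slopes.
\end{proof}

\begin{prop}[Regularity]\label{prop:regular}
  If $G$ acts geometrically on $X$ and $v_0$ is a vertex, then the
  normal geodesics with endpoints in $Gv_0$ form a regular set of
  paths in $\Gamma$.
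\end{prop}

\begin{proof}
  Take as states the triples $(v,\nabla,\sigma)$ such that, for some
  vertex $o$, the function $D(o,\cdot)$ has gradient $\nabla$ at $v$
  and $\sigma$ is a level simplex containing $v$.  Since $X$ is
  locally finite, there are finitely many over each $v$.  Suppose that
  $(y,\nabla',p(\sigma))$ and $(v,\nabla,\sigma)$ arise from a common
  $o$.  For each step from $v$ to $y$ that
  Definition~\ref{def:normal} allows at $\sigma$, join the first state
  to the second by a directed copy of the corresponding arc of
  $\Gamma$.  The accept states are those with $v\in Gv_0$ and
  $\sigma=\{v\}$, and the start states are the accept states with
  trivial gradient.  This is an automaton over $(G,\Gamma)$, and it
  accepts every normal geodesic with endpoints in $Gv_0$.

  Conversely, consider a directed path from a start state over $o$ to
  an accept state.  By Lemma~\ref{lem:propagate} and induction, the
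  gradients recorded along it are those of $D(o,\cdot)$.  The gradient
  at $v$ determines whether $\sigma$ is level, the simplex
  $p(\sigma)$, and the allowed steps.  So the recorded simplices, read
  backwards, form the trajectory of the final vertex, and the accepted
  path is a normal geodesic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
  Contractibility is Corollary~\ref{cor:contractible}.  A group acting
  geometrically on $X$ acts geometrically on $\Gamma$, so it is
  biautomatic by Theorem~\ref{thm:ft}, Proposition~\ref{prop:regular}
  and Theorem~\ref{thm:sw}.  For the corollary, apply
  Proposition~\ref{prop:metric} to the universal cover.
\end{proof}

Because the paths are canonical, the result passes to products even
when the group does not split.

\begin{cor}[Products]\label{cor:products}
  Let $X_1,\dots,X_k$ be as in Theorem~\ref{thm:main}.  A group acting
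  geometrically on $X_1\times\dots\times X_k$ by cellular isomorphisms
  of the factors, possibly permuting them, is biautomatic.
\end{cor}

\begin{proof}
  Use the strong product of the step graphs, whose metric is the
  maximum of the metrics of the factors.  Run normal geodesics in all
  factors at once, each waiting at its endpoint after it arrives.
  Theorem~\ref{thm:ft} applies in each coordinate.  For regularity,
  take the automata above with arbitrary endpoints, give each accept
  state a waiting state, and form their product.  Then discard the
  transitions in which every factor waits, and restrict the start and
  accept states to one orbit.
\end{proof}

The natural next case is that of complexes whose cells are arbitrary
products of simplices, and beyond Corollary~\ref{cor:products} we have
not settled it.  A triangular prism contributes a mixed $3$-cycle to a
link, so Lemma~\ref{lem:cycles} fails as soon as prisms are allowed.
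In particular, we do not know whether every compact nonpositively
curved complex of cubes and triangular prisms has a biautomatic
fundamental group.

\end{document}
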